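\documentclass[a4paper,12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\T}{\mathbb{T}^2}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cH}{\mathcal{H}}
\newcommand*{\cI}{\mathcal{I}}
\newcommand*{\cJ}{\mathcal{J}}
\newcommand*{\cK}{\mathcal{K}}
\newcommand*{\cX}{\mathcal{X}}
\newcommand*{\TV}{\mathrm{TV}}
\newcommand*{\HS}{\mathrm{HS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\title{Exact coupling by LQ control and the strong Feller property of the 2D Navier--Stokes equations with localized white noise}
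\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations on the two-dimensional torus with a white-in-time force that may be smooth in space and supported in an arbitrarily small disc. For every viscosity and every positive time, we prove that the transition probabilities are continuous in total variation. In particular, the semigroup is strong Feller. Without a deterministic force, or with one that the noise can cancel, the law of the flow converges exponentially fast in total variation to a unique stationary measure. The proof treats exact coupling as a control problem with a terminal constraint. The constraint is enforced by a sequence of penalized linear-quadratic problems whose penalties explode at the terminal time.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns a two-dimensional fluid stirred by a force that is white in time and acts only on a small region of space. We ask whether the law of the flow depends continuously on the initial state, and eventually forgets it, in total variation.

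Let $\T=\R^2/(2\pi\Z)^2$, and let $H$ be the space of divergence-free fields in $L^2(\T;\R^2)$ with zero mean. Let $\Pi$ be the orthogonal projection onto $H$, and set $V^j=H\cap H^j(\T;\R^2)$. Fix a viscosity $\nu>0$, a force $f\in H$, a cylindrical Wiener process $W$ on a separable Hilbert space $U$, and a Hilbert--Schmidt operator $G\colon U\to H$. With $B(u,v)=\Pi(u\cdot\nabla v)$, we consider
\begin{equation}\label{eq:NS}
du_t=\bigl(\nu\Delta u_t-B(u_t,u_t)+f\bigr)dt+G\,dW_t,\qquad u_0=x\in H.
\end{equation}
We write $P_t(x,\cdot)$ for the law of $u_t$, and $\|\mu-\mu'\|_{\TV}=\sup_\Gamma|\mu(\Gamma)-\mu'(\Gamma)|$. The semigroup is called strong Feller if $P_t$ maps bounded Borel functions to continuous functions for all $t>0$.

The classical proofs of this property require the noise to act on all sufficiently high Fourier modes. We require only that it acts somewhere in space, in the following sense.

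\begin{defi}\label{def:noise}
We call $G$ \emph{locally nondegenerate} if there are a smooth function $\chi\colon\T\to[0,\infty)$ with $\chi\not\equiv0$ and constants $A>0$, $\beta\in[1,2)$ with the following property. For every $N\ge1$ and every $\R^2$-valued trigonometric polynomial $\psi$ of degree at most $N$ with $\int\chi\psi=0$, there is $h\in U$ such that
\[
Gh=\Pi(\chi\psi),\qquad |h|\le e^{AN^\beta}\|\psi\|_{L^2}.
\]
\end{defi}

\begin{remark}\label{rem:example}
Let $(e_i)$ be the real trigonometric basis of $L^2(\T;\R^2)$, let $n_i$ be the degree of $e_i$, and write $[\psi]=\int\chi\psi/\int\chi$. Suppose that $b_i\ge c\exp(-An_i^\beta)$ for some $c>0$ and that $\sum_ib_i^2(1+n_i)^6<\infty$. The force
\[
\chi\sum_i b_i\bigl(e_i-[e_i]\bigr)\dot W^i_t
\]
has zero mean and vanishes outside the support of $\chi$, which may be any small disc. Its projection defines a locally nondegenerate Hilbert--Schmidt operator $G\colon\ell^2\to V^3$. The same is true without the constants $[e_i]$. For $b_i=e^{-n_i}$ the force is $C^\infty$ in space.

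The value $\beta=2$ fails already for the linear Stokes equation. For $\nu=1$, $\chi=1$ and $b_i=\exp(-n_i^2)$, the Cameron--Martin theorem shows that arbitrarily close initial states can have mutually singular laws at any time $t\le1$.
\end{remark}

Our main result is the following.

\begin{theo}\label{thm:main}
Let $\nu>0$ and $f\in V^3$. Assume that $G$ is Hilbert--Schmidt from $U$ to $V^3$ and locally nondegenerate. Then:

(i) For every $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous from $H$ into the probability measures with the total variation distance. In particular, the semigroup is strong Feller.

(ii) The set of ergodic stationary measures is nonempty and finite.

(iii) If $f=0$, or more generally if $f$ lies in the $V^3$-closure of the range of $G$, there is exactly one stationary measure $\mu$. Moreover, there are $C,\lambda>0$ such that
\[
\|P_t(x,\cdot)-\mu\|_{\TV}\le C\bigl(1+\|x\|_{L^2}^2\bigr)e^{-\lambda t},\qquad x\in H,\ t\ge0.
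\]
\end{theo}

\paragraph{Solution approach}
We merge two solutions with nearby initial states at a time $T$ by adding a drift $Gh$ to one of them. If $h$ is adapted and has small energy, Girsanov's theorem shows that their laws are close. To first order, the difference $y$ of the two solutions satisfies a linear equation whose coefficient is the random flow $u$. We therefore face a linear-quadratic (LQ) problem with random coefficients and the terminal constraint $y_T=0$.

Ackermann, Kruse, Petrov and Popier \cite{AKPP} solve such problems in finite dimension when the control operator is invertible, and we follow their strategy. They replace the constraint by a quadratic penalty and bound the resulting Riccati solution independently of the penalty \cite[Lemma~2.9]{AKPP}. They then deduce the constraint from the fact that a quadratic form which explodes at $T$ is a nonnegative supermartingale along the controlled state \cite[Lemma~3.2]{AKPP}. The last step needs only an inequality. Accordingly, we construct times $t_k\uparrow T$ and weights $N_k\uparrow\infty$ such that, with high probability,
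\begin{equation}\label{eq:Qintro}
Q_k=N_k\|y_{t_k}\|_{L^2}^2+\bigl(\text{Girsanov cost spent up to }t_k\bigr)
\end{equation}
is nonincreasing. This gives both $y_T=0$ and a bound on the total cost. The slack in the inequality absorbs the nonlinearity.

Two further ingredients are needed. First, the bound in \cite{AKPP} comes from steering the state along a straight line, which a localized control cannot do. We replace it by an observability estimate. Second, the controls obtained in this way depend on the future of $u$. To remove this anticipation, we write
\[
dW=\sqrt{1-\delta_k^2}\,dW^1+\delta_k\,dW^2\qquad\text{on }[t_k,t_{k+1}],
\]
with independent $W^1,W^2$ and very small $\delta_k$. We reveal $W^1$ in advance, use it to predict $u$, and shift only $W^2$. The shift is then adapted, at the price of a factor $\delta_k^{-2}$ in the cost. This price can be paid because $y_{t_k}$ is already much smaller than $\delta_k$.

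\paragraph{Related literature}
Flandoli and Maslowski \cite{FM} proved the strong Feller property for the 2D Navier--Stokes equations when all Fourier modes are forced with algebraically decaying amplitudes; see also \cite{Fe}. Exponential mixing in total variation for noise of this type is due to Goldys and Maslowski \cite{GM}. The strong Feller results of \cite{EH,RX}, for related equations, allow finitely many modes to be unforced. None of these results covers a force supported in a proper subregion.

For more degenerate noise, mixing is known in weaker metrics. This was shown in \cite{EMS,BKL} when all unstable modes are forced (see also \cite{KS}), and by Hairer and Mattingly \cite{HM1,HM2} when only a few modes are forced. The latter authors use controls of the penalized form \eqref{eq:hn} together with Malliavin calculus, and obtain the \emph{asymptotic} strong Feller property.

The closest earlier work on localized forcing is that of Shirikyan \cite{Sh1,Sh2}, who combines controllability and coupling to prove exponential mixing for the Navier--Stokes equations. There the noise is bounded, which excludes white noise, and convergence is in the dual-Lipschitz metric. For localized white noise, exponential mixing of the one-dimensional Allen--Cahn equation is studied in \cite{LXZ}. To our knowledge, the strong Feller property and mixing in total variation were open for the Navier--Stokes equations with spatially localized white noise. These two properties are what we claim as new.

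Several of our tools are standard. Exact coupling by a change of measure is used in \cite{ATW}; see \cite{BKS} for generalized couplings of SPDEs. Controlling on a shrinking sequence of time intervals goes back to \cite{LR} and was adapted to nonlinear problems in \cite{LTT}. The observability estimate is proved by the Carleman method of Fursikov and Imanuvilov \cite{FI1,FI2}. We include a full proof because we need very smooth controls and the dependence on the time horizon. Adaptedness is a real restriction in parabolic null control: for heat equations with multiplicative noise, compare the positive result \cite{LW} for analytic coefficients with the counterexample \cite{HL}. Splitting off a small Gaussian component is a familiar smoothing device, but we have not seen it used to remove anticipation.

We do not treat finite-dimensional noise, domains with boundary, or uniqueness of the stationary measure for arbitrary $f$.

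\paragraph{Outline}
Section~\ref{sec:pen} studies the penalized LQ problem for the linearized equation and bounds its value independently of the penalty (Proposition~\ref{prop:bound}). In Section~\ref{sec:sing} the penalties tend to infinity as time approaches $T$, which yields the exact coupling (Proposition~\ref{prop:TV}). Section~\ref{sec:long} deals with stationary measures. The appendix contains two weighted estimates.

\paragraph{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\T)$, and $|\cdot|$ for Euclidean and Frobenius norms and for the norm of $U$. On a time interval $I$, $\|\cdot\|_p$ is the norm of $L^p(I\times\T)$, and $\|h\|_2$ is the norm of $L^2(I;U)$. The projection onto the frequencies $j\in\Z^2$ with $|j|\le N$ is $S_N$, and ``degree'' refers to $|j|$. We set $\curl z=\partial_1z_2-\partial_2z_1$, so that $\|z\|\le\|\nabla z\|=\|\curl z\|$ on $V^1$. Constants $C$ depend only on the data in \eqref{eq:NS} and Definition~\ref{def:noise}, and subscripts indicate further dependence.

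\section{The penalized case}\label{sec:pen}

Replacing $u_t$ by $\nu^{-1}u_{t/\nu}$ multiplies $f$ and $G$ by constants, so from now on $\nu=1$. The following assumptions are in force for the rest of the paper.
\begin{enumerate}[label=\textbf{A\arabic*)}]
\item\label{A0} We have $f\in V^3$, and $G$ is Hilbert--Schmidt from $U$ to $V^3$.
\item\label{A1} The operator $G$ is locally nondegenerate, with data $\chi,A,\beta$.
\end{enumerate}
Let $I$ be a compact interval of length $\tau\in(0,1]$, which we identify with $[0,\tau]$. For $R\ge1$ define the closed convex set
\[
\cK_R(I)=\bigl\{a\in L^2(I;H):\ |a|\le R\text{ and }|\nabla a|\le R\text{ a.e.\ on }I\times\T\bigr\}.
\]
Given $a\in\cK_R(I)$, $x\in H$ and $n>0$, we minimize
\begin{equation}\label{eq:LQ}
J_n(a,x,h)=\|h\|_2^2+n\|\ell_\tau\|^2
\end{equation}
over $h\in L^2(I;U)$, where
\begin{equation}\label{eq:lin}
\partial_t\ell=\Delta\ell-B(a,\ell)-B(\ell,a)+Gh,\qquad \ell_0=x.
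\end{equation}
We start with the energy estimate.

\begin{lemma}\label{lem:energy}
Let $a\in\cK_R(I)$, and let $F\in L^2(I\times\T)$ be matrix-valued. Let $\ell\in C(I;H)\cap L^2(I;V^1)$ solve \eqref{eq:lin} with the additional term $\Pi\dv F$ on the right-hand side. Then
\[
\sup_{t\in I}\|\ell_t\|^2+\|\ell\|_4^2\le C_R\bigl(\|x\|^2+\|h\|_2^2+\|F\|_2^2\bigr).
\]
The same holds if the equation also contains the term $-B(\ell,\ell)$.
\end{lemma}

\begin{proof}
Both $B(a,\ell)$ and $B(\ell,\ell)$ are orthogonal to $\ell$, and $|\langle B(\ell,a),\ell\rangle|\le R\|\ell\|^2$. Hence
\[
\tfrac{d}{dt}\|\ell\|^2+\|\nabla\ell\|^2\le(2R+1)\|\ell\|^2+\|Gh\|^2+\|F\|^2 .
\]
Apply Gronwall's lemma and Ladyzhenskaya's inequality $\|\ell\|_{L^4(\T)}^2\le C\|\ell\|\|\nabla\ell\|$.
\end{proof}

In particular, $\ell_\tau=\cJ x+\cA h$ with bounded linear operators $\cJ$ and $\cA$ that depend on $a$.

\begin{propo}\label{prop:LQ}
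The functional \eqref{eq:LQ} has the unique minimizer
\begin{equation}\label{eq:hn}
h^n(a,x)=-\cA^*\bigl(n^{-1}\Id+\cA\cA^*\bigr)^{-1}\cJ x .
\end{equation}
The minimal value is $\langle x,Y^nx\rangle$, where $Y^n=\cJ^*(n^{-1}\Id+\cA\cA^*)^{-1}\cJ$. The map $h^n$ is continuous on $\cK_R(I)\times H$.
\end{propo}

\begin{proof}
The functional is quadratic and strictly convex in $h$, and the formulas follow from the first-order condition. Let $\ell,\ell'$ correspond to coefficients $a,a'$ and to the same $(x,h)$. Then $\ell-\ell'$ satisfies the equation of Lemma~\ref{lem:energy} with zero initial state, zero control and
\[
F=-(a-a')\otimes\ell'-\ell'\otimes(a-a').
\]
Since
\begin{equation}\label{eq:interp}
\|a-a'\|_4^2\le2R\|a-a'\|_2,\qquad a,a'\in\cK_R(I),
\end{equation}
the operators $\cJ$ and $\cA$ are norm continuous in $a$.
\end{proof}

The operator $Y^n$ plays the role of the penalized Riccati solution of \cite{AKPP} at the initial time. To bound it, we study the adjoint of \eqref{eq:lin}. After reversing time, also in the coefficient, it reads
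\begin{equation}\label{eq:adj}
\partial_tz=\Delta z+\Pi\bigl((\nabla z+\nabla z^\top)a\bigr),\qquad z_0\in H,
\end{equation}
and we have $\cJ^*z_0=z_\tau$ and $\|\cA^*z_0\|_2^2=\int_0^\tau|G^*z_t|^2dt$. Assumption \ref{A1} enters only through the next lemma. Recall that $[z]=\int\chi z/\int\chi$.

\begin{lemma}\label{lem:obs}
For all $z\in H$ and $N\ge1$ we have $\|S_N(\chi(z-[z]))\|\le Ce^{AN^\beta}|G^*z|$.
\end{lemma}

\begin{proof}
Let $\psi=S_N(\chi(z-[z]))$. By \ref{A1} there is $h\in U$ with $Gh=\Pi(\chi(\psi-[\psi]))$ and $|h|\le Ce^{AN^\beta}\|\psi\|$. Therefore
\[
\|\psi\|^2=\int\chi\psi\cdot(z-[z])=\int\chi(\psi-[\psi])\cdot z=\langle h,G^*z\rangle\le Ce^{AN^\beta}\|\psi\|\,|G^*z|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:observability}
Let $\alpha=\beta/(2-\beta)$. For every $R\ge1$ there is $c_R>0$ such that, for all $\tau\in(0,1]$ and $a\in\cK_R([0,\tau])$, every solution of \eqref{eq:adj} satisfies
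\[
\|z_\tau\|^2\le\exp\bigl(c_R\tau^{-\alpha}\bigr)\int_0^\tau|G^*z_t|^2dt .
\]
\end{lemma}

\begin{proof}
By density we may assume that $z_0\in V^2$. Since $a$ is Lipschitz in space, uniformly in time, we then have $z\in L^2(0,\tau;V^3)\cap H^1(0,\tau;V^1)$. Taking the curl of \eqref{eq:adj}, we find that $\zeta=\curl z$ satisfies
\begin{equation}\label{eq:curl}
|(\partial_t-\Delta)\zeta|\le CR\bigl(|\nabla\zeta|+|\nabla z|\bigr).
\end{equation}
Indeed, the second derivatives coming from $(\nabla z+\nabla z^\top)a$ add up to $a\cdot\nabla\zeta$.

Fix an open disc $\omega$ such that $\chi>0$ on its closure. Let $\phi$, $s=s(t)\ge\kappa$ and $\theta=\exp(s\phi-\Lambda s^\beta)$ be the weights of Appendix~\ref{sec:app}. The parameter $\Lambda$ is fixed in Step~3, and $\kappa$ is chosen last, large in terms of $\Lambda$ and $R$. The constants $C,C_1,C_2$ below do not depend on $\Lambda$, $\kappa$, $R$ or $\tau$. Set
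\begin{gather*}
\tilde z=z-[z],\qquad g=\chi\theta\tilde z,\\
\cI=s\|\theta\nabla\zeta\|^2+s^3\|\theta\zeta\|^2,\qquad \cX=s^3\|\nabla g\|^2+s^5\|g\|^2 .
\end{gather*}
Both $\cI$ and $\cX$ are integrable on $(0,\tau)$.

\emph{Step 1: $\cI$ is bounded by $\cX$.} Apply Lemma~\ref{lem:dbar} to $\tilde z$ and use $\|\theta\tilde z\|_{L^2(\omega)}\le C\|g\|$. This gives
\begin{equation}\label{eq:lower}
\|\theta\nabla z\|^2+\|\nabla(\theta\tilde z)\|^2+s^2\|\theta\tilde z\|^2\le C\bigl(s\|\theta\zeta\|^2+s^2\|g\|^2\bigr)\le Cs^{-2}(\cI+\cX).
\end{equation}
By \eqref{eq:curl} it follows that $\|\theta(\partial_t-\Delta)\zeta\|^2\le CR^2\kappa^{-1}(\cI+\cX)$. On $\omega$ we have $\tilde z=g/(\chi\theta)$, so $|\theta\zeta|\le C(|\nabla g|+s|g|)$ there. Hence $s^3\|\theta\zeta\|_{L^2(\omega)}^2\le C\cX$. For large $\kappa$, Lemma~\ref{lem:carleman} now yields
\begin{equation}\label{eq:step1}
\int_0^\tau\cI\,dt\le C_1\int_0^\tau\cX\,dt .
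\end{equation}

\emph{Step 2: high frequencies of $g$.} We have
\begin{align*}
\Delta g&=\chi\Delta(\theta\tilde z)+2\nabla\chi\cdot\nabla(\theta\tilde z)+(\Delta\chi)\theta\tilde z,\\
\Delta(\theta\tilde z)&=\theta\Delta z+2s\nabla\phi\cdot\nabla(\theta\tilde z)+\bigl(s\Delta\phi-s^2|\nabla\phi|^2\bigr)\theta\tilde z .
\end{align*}
Moreover, $|\Delta z|=|\nabla\zeta|$, and $\chi\nabla(\theta\tilde z)$ differs from $\nabla g$ by a bounded multiple of $\theta\tilde z$. Thus
\[
\|\Delta g\|\le C\bigl(\|\theta\nabla\zeta\|+s\|\nabla g\|+s^2\|g\|+\|\nabla(\theta\tilde z)\|+s\|\theta\tilde z\|\bigr),
\]
and \eqref{eq:lower} gives $s\|\Delta g\|^2\le C(\cI+\cX)$. For $M\ge1$, splitting the Fourier series of $g$ at frequency $Ms$ shows that
\begin{equation}\label{eq:step2}
\begin{split}
\cX&\le2M^{-2}s\|\Delta g\|^2+2M^2s^5\|S_{Ms}g\|^2\\
&\le C_2M^{-2}(\cI+\cX)+2M^2s^5\|S_{Ms}g\|^2 .
\end{split}
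\end{equation}
Fix $M$ such that $C_2M^{-2}(1+C_1)\le1/4$.

\emph{Step 3: low frequencies of $g$.} The function $\phi$ is entire. Shifting the contour of integration by one unit shows that the $j$-th Fourier coefficient of $e^{s\phi}$ has modulus at most $e^{Cs-|j|}$. Since $e^{s\phi}\ge1$, there is $M'$, depending only on $\phi$, such that $\vartheta=S_{M's}\theta$ satisfies $|\theta-\vartheta|\le e^{-s}\theta$ for all $s\ge1$. Because $\vartheta$ has degree at most $M's$,
\[
S_{Ms}(\vartheta\chi\tilde z)=S_{Ms}\bigl(\vartheta\,S_{(M+M')s}(\chi\tilde z)\bigr).
\]
Now fix $\Lambda=\max\phi+A(M+M')^\beta+1$. By Lemma~\ref{lem:obs},
\[
\|S_{Ms}g\|\le e^{-s}\|g\|+C\bigl(\max_{\T}\theta\bigr)e^{A(M+M')^\beta s^\beta}|G^*z|\le e^{-s}\|g\|+Ce^{-s}|G^*z| .
\]
For large $\kappa$, the last term in \eqref{eq:step2} is therefore at most $\cX/4+C|G^*z|^2$. Integrating \eqref{eq:step2} and using \eqref{eq:step1} twice, we obtain
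\[
\int_0^\tau\cI\,dt\le C\int_0^\tau|G^*z_t|^2dt .
\]

\emph{Step 4: conclusion.} On $[\tau/3,2\tau/3]$ we have $s^\beta\le C_R\tau^{-\alpha}$. On this interval, therefore, $\cI\ge\exp(-C_R\tau^{-\alpha})\|z_t\|^2$. The energy inequality for \eqref{eq:adj} gives $\|z_\tau\|^2\le e^{2R^2}\|z_t\|^2$ for $t\le\tau$. The claim follows.
\end{proof}

We arrive at an upper bound that is independent of the penalty.

\begin{propo}\label{prop:bound}
For all $n>0$ and $a\in\cK_R(I)$ we have $Y^n\le\exp(c_R\tau^{-\alpha})\Id$.
\end{propo}

\begin{proof}
Let $K=\exp(c_R\tau^{-\alpha})$ and $L=n^{-1}\Id+\cA\cA^*$. Lemma~\ref{lem:observability} gives $\cJ\cJ^*\le K\cA\cA^*\le KL$. Thus $\cJ^*L^{-1/2}$ and its adjoint $L^{-1/2}\cJ$ have norm at most $\sqrt K$. Since $Y^n=(L^{-1/2}\cJ)^*L^{-1/2}\cJ$, the claim follows.
\end{proof}

\section{The singular case}\label{sec:sing}

We now enforce the terminal constraint for the nonlinear equation. We use the following standard facts; see \cite[Chapter~2]{KS}. For $x\in H$ and $\xi\in C([0,T];V^3)$ with $\xi_0=0$, the equation
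\[
u_t=x+\int_0^t\bigl(\Delta u_r-B(u_r,u_r)+f\bigr)dr+\xi_t
\]
has a unique solution $u=\Psi(x,\xi)$ in $C([0,T];H)\cap L^2(0,T;V^1)$. The map $\Psi$ is continuous and nonanticipative, and $\Psi(x,GW)$ is the solution of \eqref{eq:NS}.

Moreover, $u$ is bounded in $W^{1,\infty}(\T)$ on $[t,T]$ for every $t>0$. Indeed, two-dimensional regularity theory bounds $u-\xi$ in $V^2$ away from time zero. There $u-\xi$ solves a heat equation whose source is bounded in $V^1$, so it is bounded in $H^{5/2}$.

The first lemma is deterministic. It says that the optimal control of the penalized problem still satisfies a supersolution inequality when the coefficient is known only approximately and the nonlinearity is present.

\begin{lemma}\label{lem:step}
For every $R\ge1$ there is $K_R^*\ge e^{c_R}$ such that the following holds for all $K\ge K_R^*$. Let $I$ have length $\tau=(c_R/\log K)^{1/\alpha}$, and let $a,u\in\cK_R(I)$ and $x\in H$ satisfy
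\[
\|u-a\|_2\le K^{-3},\qquad\|x\|\le K^{-7}.
\]
Let $h=h^{n}(a,x)$ with $n=2K^3$, and let $y\in C(I;H)\cap L^2(I;V^1)$ solve
\begin{equation}\label{eq:y}
\partial_ty=\Delta y-B(u,y)-B(y,u)-B(y,y)+Gh
\end{equation}
with $y_0=x$. Then
\[
K^{15}\|y_\tau\|^2+K^{12}\|h\|_2^2\le K^{14}\|x\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\ell$ solve \eqref{eq:lin}. Propositions~\ref{prop:LQ} and~\ref{prop:bound} give
\begin{equation}\label{eq:value}
\|h\|_2^2+2K^3\|\ell_\tau\|^2\le K\|x\|^2 .
\end{equation}
By Lemma~\ref{lem:energy} we have $\|y\|_4^2\le C_RK\|x\|^2\le C_RK^{-13}$, and by \eqref{eq:interp} we have $\|u-a\|_4^2\le2RK^{-3}$. The difference $y-\ell$ solves the linear equation of Lemma~\ref{lem:energy} with coefficient $a$, zero initial state, zero control and
\[
F=-(u-a)\otimes y-y\otimes(u-a)-y\otimes y .
\]
Consequently,
\[
\|y_\tau-\ell_\tau\|^2\le C_R\bigl(\|u-a\|_4^2+\|y\|_4^2\bigr)\|y\|_4^2\le C_RK^{-2}\|x\|^2 .
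\]
Together with \eqref{eq:value}, this yields
\begin{align*}
K^{15}\|y_\tau\|^2+K^{12}\|h\|_2^2
&\le K^{12}\bigl(2K^3\|\ell_\tau\|^2+\|h\|_2^2\bigr)+2K^{15}\|y_\tau-\ell_\tau\|^2\\
&\le C_RK^{13}\|x\|^2 .
\end{align*}
It remains to take $K_R^*$ larger than the last constant.
\end{proof}

For the rest of this section fix $T>0$, $R\ge1$ and $x,x'\in H$. Given $K_0$, define for $k\ge0$
\[
K_{k+1}=K_k^{15/14},\qquad \delta_k=K_k^{-6},\qquad \tau_k=\Bigl(\frac{c_R}{\log K_k}\Bigr)^{1/\alpha},\qquad t_k=T-\sum_{i\ge k}\tau_i,
\]
and let $I_k=[t_k,t_{k+1}]$. The sequence $(\tau_k)$ is geometric, and its sum tends to zero as $K_0\to\infty$. We can therefore choose $K^*_{R,T}\ge\max\{K_R^*,2^{14}\}$ such that $t_0\ge T/2$ whenever $K_0\ge K^*_{R,T}$. We assume this lower bound on $K_0$. Then $K_{k+1}\ge2K_k$, so $\sum_kK_k^{-6}\le2K_0^{-6}$.

Set $\delta(t)=1$ on $[0,t_0]$ and $\delta(t)=\delta_k$ on $(t_k,t_{k+1}]$. Let $W^1,W^2$ be independent cylindrical Wiener processes on $U$. Then
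\begin{equation}\label{eq:split}
W_t=\int_0^t\sqrt{1-\delta(r)^2}\,dW_r^1+\int_0^t\delta(r)\,dW_r^2
\end{equation}
is again a cylindrical Wiener process. Let $u=\Psi(x,GW)$ and
\[
\Omega_R=\Bigl\{\int_0^T\|\nabla u_t\|^2dt\le R\ \text{ and }\ u\in\cK_R([T/2,T])\Bigr\}.
\]
The probability of $\Omega_R$ does not depend on $K_0$ or $x'$, and it tends to one as $R\to\infty$. Let $(\cH_t)$ be the augmented filtration generated by the whole path of $W^1$ and by $W^2$ up to time $t$. Note that $W^2$ is a Wiener process in this filtration.

We first predict the flow on each interval.

\begin{lemma}\label{lem:predict}
There are $\cH_{t_k}$-measurable random elements $a^k$ of $\cK_R(I_k)$ such that the event
\[
\Omega^*=\Omega_R\cap\bigcap_{k\ge0}\bigl\{\|u-a^k\|_{L^2(I_k;H)}\le K_k^{-3}\bigr\}
\]
satisfies $\PP(\Omega_R\setminus\Omega^*)\le C_RK_0^{-6}$.
\end{lemma}

\begin{proof}
On $I_k$, let $\hat u$ solve \eqref{eq:NS} with initial state $u_{t_k}$ and with $dW$ replaced by $\sqrt{1-\delta_k^2}\,dW^1$. Then $\hat u$ is $\cH_{t_k}$-measurable. Let $a^k$ be its projection onto $\cK_R(I_k)$ in $L^2(I_k;H)$. On $\Omega_R$ the path $u$ belongs to this closed convex set, so $\|u-a^k\|_2\le\|u-\hat u\|_2$.

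The difference $v=u-\hat u$ starts from zero and satisfies
\[
dv=\bigl(\Delta v-B(v,u)-B(\hat u,v)\bigr)dt+\delta_kG\,dW^2 .
\]
It\^o's formula in the natural filtration of $(W^1,W^2)$ gives
\[
d\|v\|^2\le\bigl(2\|\nabla u\|_{L^\infty}\|v\|^2+\delta_k^2\|G\|_{\HS}^2\bigr)dt+2\delta_k\langle v,G\,dW^2\rangle .
\]
By localization and Fatou's lemma,
\[
\E\Bigl[\exp\Bigl(-2\int_{t_k}^t\|\nabla u_r\|_{L^\infty}dr\Bigr)\|v_t\|^2\Bigr]\le\delta_k^2\|G\|_{\HS}^2,\qquad t\in I_k .
\]
On $\Omega_R$ the exponential is at least $e^{-2R}$. Markov's inequality thus gives
\[
\PP\bigl(\Omega_R\cap\{\|v\|_2>K_k^{-3}\}\bigr)\le C_RK_k^6\delta_k^2=C_RK_k^{-6}.
\]
Summing over $k$ completes the proof.
\end{proof}

Next we define the control $h$, together with
\[
u'=\Psi\Bigl(x',\,GW+\int_0^\cdot Gh_r\,dr\Bigr),\qquad y=u'-u .
\]
Note that $y$ solves \eqref{eq:y}. Set $h=0$ on $[0,t_0]$. If $h$ has been defined up to $t_k$, then so has $y$, and we put
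\[
Q_k=K_k^{14}\|y_{t_k}\|^2+\int_0^{t_k}\delta(r)^{-2}|h_r|^2dr .
\]
This is the quantity \eqref{eq:Qintro}. On $(t_k,t_{k+1}]$ we set
\[
h=\begin{cases}h^{n_k}(a^k,y_{t_k})\ \text{ with } n_k=2K_k^3,&\text{if }Q_k\le K_0^{-12},\\[2pt] 0,&\text{otherwise.}\end{cases}
\]
By induction and Proposition~\ref{prop:LQ}, this piece of $h$ is $\cH_{t_k}$-measurable. Hence $h$ has an $(\cH_t)$-predictable version.

\begin{lemma}\label{lem:constraint}
(i) It holds a.s.\ that $\int_0^T\delta(r)^{-2}|h_r|^2dr\le K_0^{-12}$.

(ii) There is an absolute constant $C_0$ such that, if $\|x-x'\|\le e^{-C_0R}K_0^{-13}$, then $u'_T=u_T$ on $\Omega^*$.
\end{lemma}

\begin{proof}
(i) Suppose that the control is switched on during $I_k$. By Proposition~\ref{prop:bound}, the cost of this interval is at most $\delta_k^{-2}K_k\|y_{t_k}\|^2\le K_k^{14}\|y_{t_k}\|^2$. The total cost up to $t_{k+1}$ is then at most $Q_k\le K_0^{-12}$. If the control is switched off, the total cost does not change. The claim follows by induction. In particular, $u'$ is defined and continuous in $H$ on all of $[0,T]$.

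(ii) On $[0,t_0]$, Ladyzhenskaya's inequality gives $\frac{d}{dt}\|y\|^2\le2C_0\|\nabla u\|^2\|y\|^2$ for an absolute constant $C_0$. On $\Omega^*$ we therefore have $\|y_{t_0}\|\le K_0^{-13}$, that is, $Q_0\le K_0^{-12}$.

Suppose that $Q_k\le K_0^{-12}$. Then $\|y_{t_k}\|\le K_k^{-7}$, and on $\Omega^*$ all hypotheses of Lemma~\ref{lem:step} hold on $I_k$ with $K=K_k$ and $a=a^k$. Since $K_k^{15}=K_{k+1}^{14}$ and $K_k^{12}=\delta_k^{-2}$, its conclusion reads $Q_{k+1}\le Q_k$.

Thus $(Q_k)$ is nonincreasing on $\Omega^*$, and $\|y_{t_k}\|\le K_k^{-7}\to0$. By continuity, $y_T=0$.
\end{proof}

\begin{propo}\label{prop:TV}
For all $T>0$, $R\ge1$ and $x,x'\in H$,
\[
\|P_T(x,\cdot)-P_T(x',\cdot)\|_{\TV}\le\PP(\Omega_R^c)+C_{R,T}\|x-x'\|^{6/13}.
\]
\end{propo}

\begin{proof}
Let $x\ne x'$ and $K_0=(e^{C_0R}\|x-x'\|)^{-1/13}$. If $K_0<K_{R,T}^*$, the claim is trivial for a suitable $C_{R,T}$. Otherwise use the construction above and define
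\[
\frac{d\tilde\PP}{d\PP}=\exp\Bigl(-\int_0^T\delta(r)^{-1}\langle h_r,dW_r^2\rangle-\frac12\int_0^T\delta(r)^{-2}|h_r|^2dr\Bigr).
\]
By Lemma~\ref{lem:constraint}(i), Novikov's condition holds in the filtration $(\cH_t)$. Under $\tilde\PP$, the process
\[
\tilde W^2=W^2+\int_0^\cdot\delta(r)^{-1}h_r\,dr
\]
is thus an $(\cH_t)$-Wiener process, and so it is independent of $\cH_0$. The two measures agree on $\cH_0$, and $W^1$ is $\cH_0$-measurable. Hence $(W^1,\tilde W^2)$ has the same law under $\tilde\PP$ as $(W^1,W^2)$ has under $\PP$.

Replacing $W^2$ by $\tilde W^2$ in \eqref{eq:split} gives $W+\int_0^\cdot h_r\,dr$. It follows that $u'_T$ has law $P_T(x',\cdot)$ under $\tilde\PP$.

The relative entropy of $\PP$ with respect to $\tilde\PP$ is at most $K_0^{-12}/2$. By Pinsker's inequality, $\|\PP-\tilde\PP\|_{\TV}\le K_0^{-6}/2$. Lemmas~\ref{lem:predict} and~\ref{lem:constraint}(ii) now give
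\[
\|P_T(x,\cdot)-P_T(x',\cdot)\|_{\TV}\le\PP(u_T\ne u'_T)+\|\PP-\tilde\PP\|_{\TV}\le\PP(\Omega_R^c)+C_RK_0^{-6}.
\]
Inserting the value of $K_0$ completes the proof.
\end{proof}

Letting first $x'\to x$ and then $R\to\infty$ proves Theorem~\ref{thm:main}(i).

\section{Stationary measures}\label{sec:long}

The remaining assertions follow from Theorem~\ref{thm:main}(i) by standard arguments. Let $\mathfrak b=\|f\|^2+\|G\|_{\HS}^2$, where the Hilbert--Schmidt norm is taken in $H$. It\^o's formula gives
\begin{equation}\label{eq:lyap}
\E\|u_t\|^2\le e^{-t}\|x\|^2+\mathfrak b,\qquad \int_0^t\E\|\nabla u_r\|^2dr\le\|x\|^2+\mathfrak bt .
\end{equation}

\subsection{The case of a general force}

\begin{propo}\label{prop:finite}
The set of ergodic stationary measures is nonempty and finite.
\end{propo}

\begin{proof}
Existence follows from \eqref{eq:lyap}, the Krylov--Bogoliubov theorem and ergodic decomposition. The set $\mathcal C=\{x\in V^1:\|\nabla x\|^2\le2\mathfrak b\}$ is compact in $H$. By \eqref{eq:lyap} and the ergodic theorem, every ergodic stationary measure gives it mass at least $1/2$.

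Suppose that $\mu_1,\mu_2,\dots$ are distinct ergodic stationary measures, and choose $x_i\in\mathcal C$ in the support of $\mu_i$. If $\mu_i(\Gamma)=0$, then $P_1(\cdot,\Gamma)$ vanishes $\mu_i$-a.e. By continuity it vanishes at $x_i$, so $P_1(x_i,\cdot)\ll\mu_i$. The measures $\mu_i$ are mutually singular. Hence the measures $P_1(x_i,\cdot)$ are at distance one from each other. This contradicts Theorem~\ref{thm:main}(i) and the compactness of $\mathcal C$.
\end{proof}

\subsection{The case when the noise can cancel the force}

We add the following assumption.
\begin{enumerate}[label=\textbf{B\arabic*)}]
\item\label{B0} The force $f$ lies in the $V^3$-closure of the range of $G$.
\end{enumerate}
It holds for $f=0$. By \ref{A1}, it also holds for the projection of any smooth force with zero mean and compact support in $\{\chi>0\}$.

We use Harris' theorem in the form of \cite[Theorem~1.5]{HMS}. Let $(P_t)$ be a Markov semigroup on a Polish space, and let $L\ge0$ satisfy $P_tL\le Ce^{-ct}L+C$ for some $c,C>0$ and all $t\ge0$. Suppose that for every $r>0$ there are $t,\varepsilon>0$ such that
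\[
\|P_t(x,\cdot)-P_t(x',\cdot)\|_{\TV}\le1-\varepsilon\qquad\text{whenever }L(x),L(x')\le r .
\]
Then there is a unique stationary measure $\mu$, and $\|P_t(x,\cdot)-\mu\|_{\TV}\le C'(1+L(x))e^{-\lambda t}$ for some $C',\lambda>0$.

\begin{lemma}\label{lem:access}
Assume \ref{B0}. For all $r,\varepsilon>0$ there are $t,p_0>0$ such that $\PP(\|u_t\|\le\varepsilon)\ge p_0$ whenever $\|x\|^2\le r$.
\end{lemma}

\begin{proof}
Choose $t>0$ with $e^{-t}r\le\varepsilon^2/8$, and set $\xi_\sigma=\sigma f+GW_\sigma$. By \ref{B0}, the path $\sigma\mapsto-\sigma f$ lies in the support of the law of $GW$ in $C([0,t];V^3)$. For every $\eta>0$, the event $\{\sup_{\sigma\le t}\|\xi_\sigma\|_{H^3}\le\eta\}$ therefore has positive probability. This event does not depend on $x$.

The process $v=u-\xi$ solves $\partial_tv=\Delta(v+\xi)-B(v+\xi,v+\xi)$. On the above event,
\[
\tfrac12\tfrac{d}{dt}\|v\|^2+\|\nabla v\|^2\le C\eta\|v\|+C\eta\bigl(\|v\|+\eta\bigr)\|v\| .
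\]
For small $\eta$ this implies $\frac{d}{dt}\|v\|^2\le-\|v\|^2+C\eta^2$. Hence $\|v_t\|^2\le\varepsilon^2/8+C\eta^2$, and $\|u_t\|\le\varepsilon$ if $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Proposition~\ref{prop:TV}, and part (ii) is Proposition~\ref{prop:finite}.

For (iii), use (i) to choose $\varepsilon>0$ such that $\|P_1(x,\cdot)-P_1(0,\cdot)\|_{\TV}\le1/4$ whenever $\|x\|\le\varepsilon$. Given $r$, take $t$ and $p_0$ from Lemma~\ref{lem:access}, and let $\|x\|^2,\|x'\|^2\le r$. With probability at least $p_0^2$, independent solutions started at $x$ and $x'$ both lie in the $\varepsilon$-ball at time $t$. By the Markov property,
\[
\|P_{t+1}(x,\cdot)-P_{t+1}(x',\cdot)\|_{\TV}\le1-p_0^2/2 .
\]
In view of \eqref{eq:lyap}, Harris' theorem applies with $L(x)=\|x\|^2$.
\end{proof}

\appendix
\section{Two weighted estimates}\label{sec:app}

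Let $\omega\subset\T$ be an open disc. There is a trigonometric polynomial $\rho\ge0$ such that $\nabla\rho\ne0$ on $\T\setminus\omega$. To find one, compose $\cos x_1+\cos x_2$ with a diffeomorphism so that its four critical points lie in $\omega$, approximate the result in $C^1$, and add a constant.

For $p\ge1$, let $\phi=e^{p\rho}$ and $b=(4\max|\nabla^2\rho|+1)p\phi$. Since $\nabla^2\phi=p\phi\,(p\nabla\rho\otimes\nabla\rho+\nabla^2\rho)$, we can fix $p$ so large that
\begin{equation}\label{eq:phi}
\begin{gathered}
4\nabla^2\phi+b\Id\ge\Id\quad\text{on }\T,\\
4\nabla^2\phi(\nabla\phi,\nabla\phi)-b|\nabla\phi|^2\ge1\quad\text{and}\quad\Delta\phi\ge1\quad\text{on }\T\setminus\omega .
\end{gathered}
\end{equation}
For $\beta\in[1,2)$, $\tau\in(0,1]$, $\kappa\ge1$, $\Lambda>\max\phi$ and $t\in(0,\tau)$, define
\[
\gamma(t)=\frac1t+\frac1{\tau-t},\qquad s=\kappa\gamma^{1/(2-\beta)},\qquad \Phi=s\phi-\Lambda s^\beta,\qquad\theta=e^\Phi .
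\]
Then $s\ge\kappa$ and $s\ge\gamma$. At both ends of $(0,\tau)$, the weight $\theta$ vanishes faster than any power of $1/s$.

The first lemma is a Carleman estimate of Fursikov--Imanuvilov type. The term $\Lambda s^\beta$ in the weight is where the condition $\beta<2$ is used.

\begin{lemma}\label{lem:carleman}
There is $C$, depending only on $\phi$ and $\omega$, with the following property. For every $\Lambda>\max\phi$ there is $\kappa_0$ such that, for all $\kappa\ge\kappa_0$, $\tau\in(0,1]$ and $\zeta\in L^2(0,\tau;H^2)\cap H^1(0,\tau;L^2)$,
\[
\int_0^\tau\bigl(s\|\theta\nabla\zeta\|^2+s^3\|\theta\zeta\|^2\bigr)dt\le C\int_0^\tau\bigl(\|\theta(\partial_t-\Delta)\zeta\|^2+s^3\|\theta\zeta\|_{L^2(\omega)}^2\bigr)dt .
\]
\end{lemma}

\begin{proof}
We have $|\gamma'|\le\gamma^2$, $|\gamma''|\le2\gamma^3$ and $s^\beta\gamma=\kappa^{\beta-2}s^2$. Consequently,
\begin{equation}\label{eq:time}
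s|s'|+s|\partial_t\Phi|+|\partial_t^2\Phi|+s^2\le C_\Lambda\kappa^{\beta-2}s^3 .
\end{equation}
By density we may assume that $\zeta$ is smooth. Let $w=\theta\zeta$ and $q=s^2|\nabla\phi|^2+\partial_t\Phi$. Then $\theta(\partial_t-\Delta)\zeta=L_1w+L_2w$, where
\[
L_1w=-\Delta w-qw,\qquad L_2w=\partial_tw+2s\nabla\phi\cdot\nabla w+s(\Delta\phi)w .
\]
Integration by parts over $(0,\tau)\times\T$ produces no boundary terms and gives
\[
2\iint L_1w\,L_2w=\iint4s\nabla^2\phi(\nabla w,\nabla w)+\bigl(\partial_tq+2s\nabla\phi\cdot\nabla q-s\Delta^2\phi\bigr)w^2 .
\]
Here
\[
\partial_tq+2s\nabla\phi\cdot\nabla q=4s^3\nabla^2\phi(\nabla\phi,\nabla\phi)+4ss'|\nabla\phi|^2+\partial_t^2\Phi .
\]
In addition, the inequality $(L_1w)^2\ge sbw\,L_1w-\frac14s^2b^2w^2$ yields
\[
\iint(L_1w)^2\ge\iint sb|\nabla w|^2-\bigl(sbq+\tfrac12s\Delta b+\tfrac14s^2b^2\bigr)w^2 .
\]
Adding these relations and using \eqref{eq:phi} and \eqref{eq:time}, we obtain
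\[
\iint|\theta(\partial_t-\Delta)\zeta|^2\ge\iint s|\nabla w|^2+\bigl(1-C_\Lambda\kappa^{\beta-2}\bigr)s^3w^2-C\int_0^\tau\!\!\int_\omega s^3w^2 .
\]
Choose $\kappa_0$ with $C_\Lambda\kappa_0^{\beta-2}\le1/2$. Since $|\theta\nabla\zeta|\le|\nabla w|+Cs|w|$, the claim follows.
\end{proof}

The second lemma is the classical weighted estimate for the Cauchy--Riemann operator.

\begin{lemma}\label{lem:dbar}
Let $z\in H^1(\T;\R^2)$ be divergence-free, with arbitrary mean. At every fixed time,
\[
\|\theta\nabla z\|^2+\|\nabla(\theta z)\|^2+s^2\|\theta z\|^2\le C\bigl(s\|\theta\curl z\|^2+s^2\|\theta z\|_{L^2(\omega)}^2\bigr),
\]
where $C$ depends only on $\phi$ and $\omega$.
\end{lemma}

\begin{proof}
Let $D=\partial_1+i\partial_2$, $L=D-sD\phi$ and $w=\theta(z_1-iz_2)$. Then $Lw=-i\theta\curl z$ and $L^*L-LL^*=2s\Delta\phi$. By \eqref{eq:phi},
\[
\|\theta\curl z\|^2=\|L^*w\|^2+2s\int\Delta\phi\,|w|^2\ge2s\|w\|^2-Cs\|w\|_{L^2(\omega)}^2 .
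\]
This bounds $s^2\|\theta z\|^2$. For the gradient terms, use
\[
\|\nabla w\|=\|Dw\|\le\|\theta\curl z\|+Cs\|w\|,\qquad\|\theta\nabla z\|\le\|\nabla w\|+Cs\|w\| .\qedhere
\]
\end{proof}

\end{document}
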